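# Subconvexity for Asai and twisted triple product L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Π be a fixed cusp form on GL₂ over a quadratic extension of a number field. We prove subconvex bounds for the twists of its Asai L-function by Hecke characters, and for its twisted triple product central values with varying cusp forms on GL₂. The bounds hold in all aspects of the varying form at once and have explicit exponents.

## 1. Results

Let $K/F$ be a quadratic extension of number fields, $\mathbb A$ the adele ring of $F$, and $\Pi$ a unitary cuspidal representation of $\mathrm{GL}_2(\mathbb A_K)$. Let $\omega$ be the restriction of its central character to $\mathbb A^\times$. The Asai lift $\mathrm{As}\,\Pi$ is automorphic on $\mathrm{GL}_4(\mathbb A)$, and in general it is cuspidal [Ra, Kr].

Write $C(\cdot)$ for the analytic conductor. Let $\theta=7/64$ be the exponent towards the Ramanujan conjecture of Kim–Sarnak and Blomer–Brumley [BB]. Our L-functions omit the archimedean factors.

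**Theorem 1.** For every unitary Hecke character $\chi$ of $F$,
$$L(\tfrac12,\mathrm{As}\,\Pi\otimes\chi)\ll_{\Pi,\varepsilon}C(\chi)^{1-\frac{1-2\theta}{8}+\varepsilon}=C(\chi)^{1-\frac{25}{256}+\varepsilon}.$$

**Theorem 2.** For every cuspidal representation $\pi$ of $\mathrm{GL}_2(\mathbb A)$ with central character $\omega^{-1}$,
$$L(\tfrac12,\mathrm{As}\,\Pi\times\pi)\ll_{\Pi,\varepsilon}C(\pi)^{1-\frac{1-2\theta}{14}+\varepsilon}=C(\pi)^{1-\frac{25}{448}+\varepsilon}.$$

In both cases the convexity exponent is $1$. There are no coprimality, temperedness or archimedean hypotheses. For example, let $f$ be a Bianchi newform or a Hilbert newform over a real quadratic field, and let $\chi$ be a Dirichlet character modulo $q$. Then
$$L(\tfrac12+it,\mathrm{As}f\otimes\chi)\ll_{f,\varepsilon}(q(1+|t|))^{231/256+\varepsilon}.$$
The implied constants come partly from compactness, and we claim no uniformity in $\Pi$.

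**Previous results.** For general $\Pi$, the best individual bounds I know come from theorems about all of $\mathrm{GL}_n$.

- Soundararajan and Thorner [ST] save a power of a logarithm.
- Over $\mathbb Q$, Nelson [Ne] gives the exponent $1-\frac1{1272}+\varepsilon$ in the $t$-aspect. See also Yang [Ya].
- Hu and Nelson [HN] obtain a power saving for Dirichlet characters of *square* conductor.

I know of no earlier power saving, for general $\Pi$, for characters of prime conductor or for $\pi$ of growing level. Work of Luo and of Li and Qi (see [LQ]) concerns moments as $\Pi$ varies. The split analogue $K=F\times F$ has a large literature [BR, Ve, MV, BJN, HMN, Mi]. It rests on regrouping a product of two forms, and this has no direct counterpart when $K$ is a field.

**Method.** Cheng [Ch] bounds the $L^2$-norm of a form over $K$ restricted to the modular curve. He expands it into twisted triple product L-values, and his key tool is an identity that splits Ichino's local integral into two Rankin–Selberg integrals.

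We run this argument backwards, estimating a restricted norm geometrically in order to bound the L-values. We use the identity in both directions. It evaluates local periods, and it transfers lower bounds for local periods to Asai zeta integrals.

Two further steps are needed. Sections 3 and 4 show that one fixed vector of $\Pi$ detects $\pi$ on a Hirzebruch–Zagier cycle of discriminant about $C(\pi)$. Section 5 proves that these cycles equidistribute with an explicit rate, using theta series as in [HZ]. Equidistribution with an unspecified rate is treated in [EMMV]. The amplification in Section 6 follows Venkatesh [Ve].

## 2. Conventions and quoted results

For Theorem 1 put $\pi=\chi\boxplus\chi^{-1}\omega^{-1}$, so that $C(\pi)\asymp C(\chi)^2$. In both theorems put $C=C(\pi)$, and write $A\lessapprox A'$ for $A\ll_\varepsilon C^\varepsilon A'$.

It suffices to show that every sequence of $\pi$ with $C\to\infty$ and nonzero central values has a subsequence on which the bound holds. We pass to subsequences freely. "Fixed" means independent of the term of the sequence.

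Fix a nontrivial character $\psi$ of $F\backslash\mathbb A$. Put
$$n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad a(y)=\mathrm{diag}(y,1),\qquad t(y)=\mathrm{diag}(y,y^{-1}).$$
For semisimple $G$, the quotient $[G]=G(F)\backslash G(\mathbb A)$ carries its probability measure. At a finite place, $\mathcal O,\mathfrak p,\varpi,q$ have their usual meanings, and $c(\pi_v)$ is the conductor exponent.

For a quaternion algebra $D_v$ over $F_v$, give $H_v=D_v^\times/F_v^\times$ the local Tamagawa measure. For vectors $\Phi,\phi$ in the Jacquet–Langlands transfers of $\Pi_v,\pi_v$ to $(D_v\otimes K_v)^\times$ and $D_v^\times$, put
$$I_v(\Phi,\phi)=\int_{H_v}\langle h\Phi,\Phi\rangle\langle h\phi,\phi\rangle\,dh.$$
This converges absolutely because $3\theta<1/2$. We use the following known results. The identities in them extend to smooth vectors by continuity.

**(A) Spectral gap** ([BB], [MV, §2.5]). Local components of generic unitary automorphic representations of $\mathrm{GL}_2$ are $\theta$-tempered. For a fixed finite set of places $S$, a $\theta$-tempered unitary representation of $\mathrm{GL}_2(F_S)$ satisfies
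$$\langle a(y)f,f'\rangle\ll |y|^{1/2-\theta-\varepsilon}\mathcal S(f)\mathcal S(f')\qquad(|y_v|\ll1\text{ for }v\in S).$$
The Sobolev norm $\mathcal S$ involves boundedly many derivatives and a bounded power of the level.

**(B) Dichotomy** (Prasad, Loke, Gan; see [Ch, §5.2]). At most one $D_v$ has $I_v\not\equiv0$.

**(C) Central values** ([Ic], [PS]). Let $\pi$ be cuspidal with $L(\frac12,\mathrm{As}\,\Pi\times\pi)\ne0$. Then there is a quaternion algebra $D/F$ with $I_v\not\equiv0$ for all $v$. Put $H=D^\times/F^\times$. If $\Phi,\phi$ are factorizable unit vectors and all data are unramified outside a finite set $S'$, then
$$\Big|\int_{[H]}\Phi\phi\Big|^2\asymp\Big|\frac{L^{S'}(\frac12,\mathrm{As}\,\Pi\times\pi)}{L^{S'}(1,\mathrm{Ad}\,\Pi)L^{S'}(1,\mathrm{Ad}\,\pi)}\prod_{v\in S'}I_v(\Phi_v,\phi_v)\Big|.$$
Also $L(1,\mathrm{Ad}\,\pi)\lessapprox1$ by [Li].

**(D) The splitting identity** ([Ch, §6.3], extending Michel–Venkatesh, Hsieh and Ishikawa). Let $E$ be an étale quadratic algebra over $k=F_v$. Let $\sigma$ be an irreducible generic representation of $\mathrm{GL}_2(E)$ and $\sigma'$ an irreducible induced representation of $\mathrm{GL}_2(k)$. Assume that both are unitary and $\theta$-tempered, and that the product of their central characters is trivial on $k^\times$.

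Realize $\sigma$ in its Whittaker model for a character of $E/k$, and put $\mathcal R(W,f)=\int_{N(k)\backslash\mathrm{PGL}_2(k)}Wf$. Then, for $\tilde W,\tilde f$ in the contragredients,
$$\int_{\mathrm{PGL}_2(k)}(hW,\tilde W)(hf,\tilde f)\,dh=c_v\,\mathcal R(W,f)\,\mathcal R(\tilde W,\tilde f).$$
The pairings are the integrals over $a(E^\times)$ and over the maximal compact subgroup. With standard measures, $c_v\asymp1$ uniformly in $v$.

**(E) Local facts.** Let $v$ be finite and $M\subset D_v$ a maximal order. Put $U(m)=1+\varpi^mM$ and $U(0)=M^\times$.

1. Suppose $K_v$ is a field and $\mu$ is a character of $K_v^\times$ extending the central character of $\pi_v$. For one of the two algebras $D_v$, the transfer $\pi_v^D$ has a nonzero $\mu$-eigenvector [Tu, Sa].
2. Suppose $K_v$ is an unramified field, $\pi_v$ has trivial central character, and $c=c(\pi_v)$. Take $D_v$ of invariant $(-1)^c$ and $M\supset\mathcal O_{K_v}$. Then $(\mathcal O_{K_v}+\varpi^{\lfloor c/2\rfloor}M)^\times$ fixes a nonzero vector of $\pi_v^D$ [Gr].
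3. Let $m$ be least such that $U(m)$ fixes a nonzero vector of $\pi_v^D$. Then $c(\pi_v)\le2m$ if $D_v$ is split, and $c(\pi_v)\le 2m+1$ otherwise. For fixed central character, $m=c(\pi_v)/2+O(1)$. These are the standard relations between depth and conductor [BH].

At every place, the Kirillov model contains $C_c^\infty(F_v^\times)$ among its smooth vectors.

**(F) Parametrix** ([DL]). For a Lie group and any $d$, there are compactly supported, $d$ times continuously differentiable functions $u_0,u_1$ and an element $\Delta$ of the enveloping algebra such that $f=u_0*f+u_1*\Delta f$ for all smooth $f$. Here $(u*f)(x)=\int u(g)f(xg)\,dg$.

## 3. Test vectors

In this section put $k=F_v$ and $E=K_v$, and drop the subscript $v$ from representations. For $r\in k$ define
$$D_r=\Big\{h(\alpha,\beta)=\begin{pmatrix}\alpha&\beta\\r\bar\beta&\bar\alpha\end{pmatrix}:\alpha,\beta\in E\Big\}=E+Ej,\qquad j=h(0,1).$$
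For $r\ne0$ this is a quaternion algebra with $D_r\otimes E=M_2(E)$. Its norm form is $N\alpha-rN\beta$. The measure on $H_r=D_r^\times/k^\times$ is therefore $|r|\,d_rh$, where $d_rh$ is the quotient of $|\det h|^{-2}d\alpha\,d\beta$ by a Haar measure on $k^\times$ independent of $r$.

If $E=k\times k$, the first projection identifies $D_r$ with $M_2(k)$ by
$$h(\alpha,\beta)\mapsto\begin{pmatrix}\alpha_1&\beta_1\\r\beta_2&\alpha_2\end{pmatrix}.$$
The second projection is the conjugate of the first by $j$.

**Proposition 3.**

(a) Let $v$ be finite and odd, with $E,\Pi,\psi$ unramified. Put $r=\varpi^{c(\pi)}$ and let $\Phi$ be a spherical unit vector. There is a unit vector $\phi\in\pi^{D_r}$ with $|I_v(\Phi,\phi)|\gg|r|$, uniformly in $v$.

(b) Fix any $v$ and suppose $C(\pi_v)\to\infty$. Along a subsequence there are a fixed smooth vector $\Phi$, elements $r$ with $|r|\asymp C(\pi_v)^{-1}$, and unit vectors $\phi\in\pi^{D_r}$ with $|I_v(\Phi,\phi)|\gg|r|$.

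(c) Fix any $v$ and suppose $C(\pi_v)$ is bounded. Along a subsequence there are a fixed $D_v$, a fixed $\Phi$, and unit vectors $\phi$ with $|I_v(\Phi,\phi)|\gg1$.

### Proof of (a)

After unramified twists we may assume that all central characters are trivial. The case $c=c(\pi)=0$ is Ichino's unramified computation, so let $c\ge1$. The image $J$ of $(\mathcal O_E+\mathcal O_Ej)^\times$ in $H_r$ has volume $\asymp q^{-c}$.

We realize an unramified representation on functions of a row vector that are homogeneous of degree $|\cdot|^{-1-2s}$, where $|\Re s|\le\theta$. The action is $(gf)(w)=|\det g|^{1/2+s}f(wg)$. The spherical vector is $f(x,y)=\max(|x|,|y|)^{-1-2s}$. A tilde means that $s$ is replaced by $-s$.

*Suppose $E$ is a field.* Take $\phi$ fixed by $J$, using (E2).

If $c=1$, then $H_r=J\sqcup Jj$ and $I_v=\mathrm{vol}(J)(1\pm\langle j\Phi,\Phi\rangle)$. This suffices, because
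$$|\langle j\Phi,\Phi\rangle|\le \frac{q^{2\theta}+q^{-2\theta}}{q+q^{-1}}$$
is bounded away from $1$.

If $c\ge2$, put $f'(x,y)=\max(|x|_E,|\varpi y|_E)^{-1-2s}$ and $f^0(x,y)=|x|_E^{-1-2s}1_{|y|\le|x|}$. Then
$$f-q^{-2-4s}f'=(1-q^{-2-4s})f^0.$$
The vector $f'$ is fixed by $(\mathcal O_E+\varpi^{-1}\mathcal O_Ej)^\times$. By (E3) this group fixes no nonzero vector of $\pi^{D_r}$. Hence $f'$ and $\tilde f'$ contribute nothing to $I_v$.

The support of $f^0$ in $\mathbb P^1(E)$ is the $J$-orbit of $[1:0]$, and the stabilizer of this point in $H_r$ lies in $J$. For the invariant pairing $\int_E f(1,y)\tilde f(1,y)\,dy$ we therefore have $(hf^0,\tilde f^0)=1_J(h)$, while $(f,\tilde f)=1+q^{-2}$. Thus
$$I_v=\mathrm{vol}(J)\,\frac{(1-q^{-2-4s})(1-q^{-2+4s})}{1+q^{-2}}\asymp q^{-c}.$$

*Suppose $E=k\times k$.* Write $\Pi=\Pi_1\otimes\Pi_2$, realize $\Pi_2$ as above, and let $\phi$ be the newvector. We must compute the usual trilinear integral with $f$ replaced by
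$$jf=f_c,\qquad f_c(x,y)=q^{-c(1/2+s)}\max(|x|,|\varpi^cy|)^{-1-2s}.$$
With $f^0(x,y)=|y|^{-1-2s}1_{|x|\le|\varpi^cy|}$ we have
$$f_c-q^{-1/2-s}f_{c-1}=q^{c(1/2+s)}(1-q^{-1-2s})f^0.$$
The vector $f_{c-1}$ is $K_0(\mathfrak p^{c-1})$-invariant, so it contributes nothing.

Apply (D) with $\sigma=\Pi_1\otimes\pi$ and $\sigma'=\Pi_2$. The normalized Whittaker newvectors have norms $\asymp1$, and
$$\mathcal R(W_{\Pi_1}\otimes W_\pi,f^0)=\frac{L(\frac12+s,\Pi_1\times\pi)}{[\mathrm{GL}_2(\mathcal O):K_0(\mathfrak p^c)]}$$
has size $\asymp q^{-c}$. The same holds with $-s$. Hence $|I_v|\asymp q^c q^{-2c}$. ∎

### Proof of (c)

There are finitely many discrete series of bounded conductor and given central character. For these the claim follows from (C).

Otherwise we may assume that the $\pi_v$ are induced from convergent pairs of characters. The limit $\mu_1\boxplus\mu_2$ is irreducible, unitary and $\theta$-tempered. For it, $\mathcal R(W,f)$ is the pairing of $f$ with the vector
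$$g\mapsto\int_{k^\times}W(a(y)g)\mu_1(y)|y|^{-1/2}d^\times y$$
of the dual representation. This vector is nonzero for a suitable $W\in C_c^\infty(E^\times)$. The same applies to the contragredients, so $I_v\not\equiv0$ by (D).

Choose $\Phi$ and a vector $\phi$, finite under the maximal compact subgroup, with $I_v(\Phi,\phi)\neq0$. Move $\phi$ in a flat family. By (A) and dominated convergence, the integrals converge to this nonzero value. ∎

### Proof of (b)

As $r\to0$, the group $D_r^\times$ contracts, in the sense of Inönü and Wigner, to the upper triangular group $D_0^\times$. We show that $I_v/|r|$ tends to a nonzero integral over $H_0$.

**Lemma 4.** Along a subsequence there are $r$ with $|r|\asymp C(\pi_v)^{-1}$ and unit vectors $\phi\in\pi^{D_r}$ with the following properties.

1. The $\phi$ are uniformly smooth in the coordinates $(\alpha,\beta)$. At a finite place this means that a fixed neighbourhood of $(1,0)$ fixes $\phi$. At an infinite place it means that each fixed monomial in the Lie algebra elements $\alpha+\beta j$ sends $\phi$ to a vector of bounded norm.
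2. The functions $\langle h(\alpha,\beta)\phi,\phi\rangle$ converge locally uniformly on $E^\times\times E$. The limit $p$ is therefore continuous and positive definite on $D_0^\times$.
3. The probability measure $\nu$ on $E$ defined by $p(1,\beta)=\int\psi_E(-\beta z)\,d\nu(z)$ has $\nu(E^\times)=1$. Here $\psi_E=\psi\circ\mathrm{tr}$.

*Proof.* At a finite place, (2) follows from (1) along a subsequence. There are four cases.

*Finite and split.* Take $r=\varpi^{c(\pi)}$ and let $\phi$ be the newvector. Then (1) holds. Since the central character is fixed, eventually $L(s,\pi)=L(s,\tilde\pi)=1$. For an unramified additive character, the Kirillov functions of $\phi$ and $j\phi$ then have absolute value proportional to $1_{\mathcal O^\times}$. Their squared absolute values give the two marginals of $\nu$, up to scaling. This proves (3).

*Finite and nonsplit.* Fix $\mu$ as in (E1) and let $\phi\in\pi^D$ be a unit $\mu$-eigenvector. We may assume that $D$ is fixed. Fix $M\supset\mathcal O_E$, let $m$ be as in (E3), and let $N$ be least such that $U(N)$ fixes $\phi$. We claim that $N=m+O(1)$.

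This is clear for the division algebra, where $U(m)$ is normal. Let $M=M_2(\mathcal O)$, and suppose that $n=N-A\ge m$ for a large constant $A$. Decompose $\phi$ under the characters $1+Y\mapsto\psi_0(\mathrm{tr}\,XY)$ of the abelian group $U(n)/U(N)$, where $\psi_0$ is unramified. Some nonzero component has $\|X\|=q^N$.

That component is fixed by $1+\varpi^n\mathcal O_E$, so $X\in E^\perp+\varpi^{-n}M$. The determinant is anisotropic on $E^\perp$. Hence $|\det X|\gg q^{2N}$, with a constant independent of $A$ once $A$ is large.

By irreducibility, the component is not orthogonal to every translate of $\pi^{U(m)}$. Its character is therefore trivial on $U(n)\cap gU(m)g^{-1}$ for some $g$. So $X\in\varpi^{-m}gMg^{-1}+\varpi^{-n}M$, and
$$|\det X|\le\max(q^{2m},q^{N+n})=q^{2N-A}.$$
This contradiction proves the claim.

Fix a nonzero $j_0\in M\cap E^\perp$, and put $j=\varpi^Nj_0$ and $r=j^2$. Then $|r|\asymp q^{-c(\pi)}$ and (1) holds. For a large constant $A$, the set
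$$\{h(\alpha,\beta):\alpha\in1+\varpi^A\mathcal O_E,\ \beta\in\varpi^{-A}\mathcal O_E\}$$
is eventually a group containing $U(m-1)$. The average of $\phi$ over it vanishes. In the limit, $\int_{\varpi^{-A}\mathcal O_E}p(1,\beta)\,d\beta=0$, so $\nu(\{0\})=0$.

*Infinite and split.* Let $\phi$ be a fixed unit function in $C_c^\infty(k^\times)$ in the Kirillov model. The action of the upper triangular group does not depend on $\pi$.

By the Casimir relation, the lower nilpotent element acts as $(2\pi iy)^{-1}(\lambda+\mathcal D)$. Here $\mathcal D$ is a fixed differential operator and $\lambda\in k$ is the normalized Casimir eigenvalue, so $|\lambda|_k\asymp C(\pi_v)$. For $k=\mathbb C$ this describes the holomorphic part of the action. The antiholomorphic part has $\bar y,\bar\lambda$ in place of $y,\lambda$.

Take $r=1/\lambda$. Then (1) holds. On $C_c^\infty(k^\times)$, the generators of the group $\beta_2\mapsto h(1,(0,\beta_2))$ converge to multiplication operators, for which this space is a core. By the Trotter–Kato theorem the group converges strongly, locally uniformly, to multiplication by $\psi(\kappa\beta_2/y)$, with $\kappa\ne0$ constant. This gives (2), and
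$$p(1,\beta)=\int\psi(\beta_1y+\kappa\beta_2/y)\,|\phi(y)|^2d^\times y$$
gives (3).

*The case $E=\mathbb C$, $k=\mathbb R$.* Take $r>0$ if $\pi$ is a principal series and $r<0$ if it is discrete. Then $\pi^{D_r}$ has orthonormal $E^\times$-weight vectors $e_m$. The weights $m$ have a fixed parity and eventually include every given integer of that parity.

With suitable phases and orientation, the Lie algebra element $\beta j$ acts by
$$e_m\mapsto\beta\gamma_me_{m+2}-\bar\beta\gamma_{m-2}e_{m-2},\qquad\gamma_m^2=|r|\,|\lambda+O(1+m^2)|,$$
where $\gamma_m\geq0$ and $|\lambda|\asymp C(\pi_v)$. Take $|r|=1/|\lambda|$ and $\phi=e_0$ or $e_1$. Then (1) holds. These operators converge on the basis to multiplication by $\beta z-\bar\beta\bar z$ on $L^2(S^1)$. Trotter–Kato gives (2), and $\nu$ is the uniform measure on a circle of positive radius. ∎

**Lemma 5.** Let $W$ be a smooth compactly supported function in the Kirillov model of a unitary generic representation of $\mathrm{GL}_2$ over a local field. If $\gamma$ has lower left entry $\gamma_{21}$, then for every $A$,
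$$\langle\gamma W,W\rangle\ll_{W,A}\Big(\frac{|\det\gamma|}{\|\gamma\|^2}+\frac{|\gamma_{21}|}{\|\gamma\|}\Big)^A.$$

*Proof.* Let $e$ be the upper nilpotent matrix, $e_1$ the first basis column, and $\eta(\gamma)=\|\gamma e_1\|/\|\gamma\|$. Up to a scalar write $\gamma=k_1a(y)k_2$, with $|y|\le1$ and $k_i$ in the maximal compact subgroup.

Both $y$ and the lower left entry of $k_2$ are $O(\eta)$. So a unit multiple $X$ of $k_2^{-1}ek_2$ satisfies
$$\|X-e\|\ll\eta,\qquad\|\gamma X\gamma^{-1}\|\ll\eta.$$

In the nonarchimedean case, the average of $(1+xe)W$ over a sufficiently large fixed ball of $x$ is zero. If $\eta$ is small, then on this ball $(1+xX)W=(1+xe)W$, and $\gamma(1+xX)\gamma^{-1}$ fixes $W$. Averaging gives $\langle\gamma W,W\rangle=0$.

In the archimedean case, $C_c^\infty$ is stable under the Lie algebra, and $e$ acts invertibly on it. Over $\mathbb C$ we use the holomorphic part of the action. For $W_1,W_2\in C_c^\infty$,
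$$\langle\gamma eW_1,W_2\rangle=\langle\gamma(e-X)W_1,W_2\rangle+\langle\gamma W_1,(\gamma X\gamma^{-1})^*W_2\rangle,$$
where $*$ denotes the operator adjoint. The right side is a sum of matrix coefficients of fixed vectors in $C_c^\infty$, with coefficients $O(\eta)$. We iterate this identity.

In both cases $\langle\gamma W,W\rangle\ll_A\eta(\gamma)^A$. By unitarity the same holds with $\gamma^{-1}$ in place of $\gamma$. Finally,
$$\eta(\gamma)\eta(\gamma^{-1})\ll\frac{|\det\gamma|+|\gamma_{21}|\|\gamma\|}{\|\gamma\|^2}.\qquad∎$$

We now prove (b). Take $r,\phi$ from Lemma 4 and a fixed $W\in C_c^\infty(E^\times)$, a pure tensor if $E$ is split. Put $\rho(h)=\|(\alpha,\beta)\|^2/|\det h|$, using a sup norm on $E^2\cong k^4$. Normalizing $\|(\alpha,\beta)\|\asymp1$ shows that $\{\rho\le R\}$ has $d_rh$-measure $O(R^2)$.

Apply Lemma 5, using the larger component of $h$ if $E$ is split. It gives
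$$\langle hW,W\rangle\ll_A(\rho(h)^{-1}+|r|)^A.$$
So for fixed $A_0$ and large $A$, the region $R\le\rho\le|r|^{-A_0}$ contributes $O(R^{-1})+o(1)$ to $I_v/|r|$.

For the region $\rho>|r|^{-A_0}$, write $r=r_0Nz$ with $r_0$ in a fixed finite set and $\|z^{\pm1}\|\ll|r|^{-O(1)}$. Conjugation by $a(z)$ identifies $H_r$ with $H_{r_0}$. It changes $\rho$, the measure and the Sobolev norms by factors $|r|^{O(1)}$.

By (A) and Lemma 4(1), the integrand is $\ll|r|^{-O(1)}\rho^{-3/2+3\theta+\varepsilon}$. On $H_{r_0}$ the set $\{\rho\le R\}$ has measure $O(R)$. This region therefore contributes $O(|r|^{A_0/10-O(1)})$, which is $o(1)$ for large $A_0$.

For small $r$, the region $\rho\le R$ lies in a fixed compact subset of $(E^\times\times E)/k^\times$. Lemma 4(2) now gives
$$\frac{I_v(W,\phi)}{|r|}\longrightarrow I_0(W,W),\qquad I_0(W,W')=\int_{H_0}\langle hW,W'\rangle\,p(h)\,d_0h.$$

It remains to find $W$ with $I_0(W,W)\ne0$. Write $p$ as a matrix coefficient of a unitary representation of $D_0^\times$. The spectral theorem gives complex measures $\nu_\alpha$ with
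$$p\big(n(\beta)h(\alpha,0)\big)=\int\psi_E(-\beta z)\,d\nu_\alpha(z).$$
They are continuous in $\alpha$ for the total variation norm, and $\nu_1=\nu$. Fourier inversion in $\beta$ shows that $I_0(W,W')$ is a nonzero constant times
$$\int_{E^\times/k^\times}\int_{E^\times}\omega_\Pi(\bar\alpha)\,W(z\alpha/\bar\alpha)\,\overline{W'(z)}\,|z|_E^{-1}\,d\nu_\alpha(z)\,d^\times\alpha.$$

The map $(z,\alpha)\mapsto(z\alpha/\bar\alpha,z)$ is a closed embedding into $E^\times\times E^\times$. If $I_0$ vanished identically, then $\nu_\alpha$ would vanish on $E^\times$ for almost all $\alpha$. By continuity this would hold for $\alpha=1$, contradicting Lemma 4(3).

Polarization, in each factor separately if $E$ is split, now gives the required $W$. Take $\Phi=W$. ∎

## 4. The cycle attached to π

Let $D$ be given by (C). For Theorem 1 take $D=M_2(F)$. The algebra $B=D\otimes K$ can ramify only where $\Pi$ is a discrete series, so we may assume that $B$ is fixed.

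Fix an $F$-form of $B$. Let $*$ be the composite of its Galois conjugation with the main involution. Let $V=\{z\in B:z^*=z\}$, with the reduced norm $Q$ as quadratic form. This is a quaternary space over $F$ with discriminant field $K$.

The action $b\cdot z=bzb^*$ identifies $G=B^\times/K^\times$ with the projective group of proper similitudes of $V$. Put $O=\mathrm{SO}(V)$. There are natural maps $B^1\to O\to G$, where $B^1$ is the norm one group.

For any $F$-form $D'\subset B$, the group $D'^\times/F^\times$ fixes a unique line $F\xi\subset V$, and $Q(\xi)\ne0$. It is the stabilizer of this line in $G$, and it is identified with the stabilizer $H_\xi$ of $\xi$ in $O$. Indeed, over $\bar F$ it is the diagonal subgroup of $\mathrm{PGL}_2\times\mathrm{PGL}_2$ acting on the projective space of $M_2$. The same statements hold locally.

Where $B_v$ is split, fix an isomorphism $B_v\cong M_2(K_v)$. Then $V_v$ is similar to the space of Hermitian matrices, with form $\det$ and action $z\mapsto bz\,{}^t\bar b$. Direct multiplication shows that $D_r^\times$ fixes the line through $\mathrm{diag}(1,-r)$.

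Choose these identifications compatibly with a fixed order of $B$ and a fixed lattice $\Lambda\subset V$. Then, for almost all $v$, the lattice $\Lambda_v$ consists of the integral Hermitian matrices and the similitude factor is a unit.

By finiteness of class numbers,
$$B^\times(\mathbb A_K)=B^\times\,\mathbb A_K^\times\,B^1_\infty\,\Omega,\tag{1}$$
where $\Omega$ is a finite union of cosets of a compact open subgroup of the finite adelic group.

Fix a finite set $S$ containing the infinite and even places. Take it so large that all fixed data, including $\Omega$, are unramified and integral outside $S$, and that $S$ generates the class group of $F$. Let $S'$ be the union of $S$ with the places where $\pi$ ramifies.

Call $x\in V(\mathbb A)$ *admissible* if $x_v$ lies in a fixed compact subset of $V_v\smallsetminus\{0\}$ for $v\in S$, and is a primitive vector of $\Lambda_v$ for $v\notin S$.

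**Proposition 6.** Along a subsequence there is a fixed smooth factorizable unit vector $\Phi\in\Pi^B$, spherical outside $S$, with the following property. For each $\pi$ there are an embedding $D\subset B$ with fixed line $F\xi$, an element $g\in B^1_\infty$, an idele $y$ and unit vectors $\phi_v$ such that:

- $x=y\,g^{-1}\xi$ is admissible;
- $|Q(x)|_{\mathbb A}\asymp C^{-1}$, and $Q(x_v)$ is a unit for $v\notin S'$;
- $\prod_{v\in S'}|I_v(g_v\Phi_v,\phi_v)|\gtrapprox C^{-1}$.

*Proof.* Apply Proposition 3(a) outside $S$, and (b) or (c) in $S$. This gives local algebras $D'_v$ and a fixed vector $\Phi'$.

We have $D'_v\cong D_v$. For Theorem 2 this follows from (B) and (C). For Theorem 1 both algebras are split, since $\pi_v$ is induced. So we may regard $D'_v$ as a subalgebra of $B_v$. Let $x'_v$ span its fixed line. We take $x'_v=\mathrm{diag}(1,-r)$ in cases (a) and (b), and a fixed vector in case (c). Then $x'$ is admissible and $|Q(x')|\asymp C^{-1}$.

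By Skolem–Noether, $D_v=b_vD'_vb_v^{-1}$ for some $b_v\in B_v^\times$. We may take $b_v\in\mathrm{GL}_2(\mathcal O_{K_v})$ for almost all $v$, since unimodular Hermitian matrices are equivalent there.

Write $b=\gamma zgc$ as in (1). Replace $D$ by $\gamma^{-1}D\gamma$, and put $x=c\cdot x'$ and $\Phi=c\Phi'$. There are only finitely many such $\Phi$, so we may fix one. Transport of structure preserves the local integrals. We lose a constant at each place of $S'$, hence $O(C^\varepsilon)$ in all. ∎

## 5. Equidistribution of the cycles

Let $\xi\in V(F)$ be anisotropic, let $g\in O(\mathbb A)$ and $y\in\mathbb A^\times$, and suppose that $x=yg^{-1}\xi$ is admissible. Put $\varrho=|Q(x)|_{\mathbb A}$.

Let $\mathfrak l$ be an ideal of norm $\ell$ with at most four prime factors, counted with multiplicity. Assume that these primes lie outside $S$, split in $K$, and do not divide $Q(x)$. At $\mathfrak p^n\Vert\mathfrak l$ we have $V_{\mathfrak p}\cong M_2(F_{\mathfrak p})$. The group $\Gamma_0(\mathfrak p^n)\subset\mathrm{SL}_2(\mathcal O)$ embeds in $O(F_{\mathfrak p})$ by left multiplication.

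We say that a smooth function $\Psi$ on $[O]$ has *level* $\mathfrak l$ if it is invariant under:

- these groups $\Gamma_0(\mathfrak p^n)$;
- $\mathrm{SO}(\Lambda_v)$ at the other $v\notin S$;
- fixed open subgroups at the finite $v\in S$.

Let $\|\cdot\|_{\infty,d}$ and $\|\cdot\|_{2,d}$ be the sup and $L^2$ Sobolev norms with $d$ archimedean derivatives.

**Proposition 7.** There is a fixed $d$ such that, for $\Psi$ of level $\mathfrak l$,
$$\int_{[H_\xi]}\Psi(hg)\,dh-\int_{[O]}\Psi\ \ll\ \ell^{1+\varepsilon}\varrho^{1/2-\theta-\varepsilon}\|\Psi\|_{\infty,d}.$$

We first bound Fourier coefficients. For $f$ on $[\mathrm{SL}_2]$ and $m\in F$, put
$$f_m(s)=\int_{F\backslash\mathbb A}f(n(u)s)\psi(-mu)\,du.$$

**Lemma 8.** Let $f$ be smooth on $[\mathrm{SL}_2]$. Suppose it is invariant under $\Gamma_0(\mathfrak l)$ outside $S$ and under fixed open subgroups at the finite $v\in S$. Let $m\ne0$, and suppose that the idele $r=my^2$ is bounded at $S$, integral outside $S$, and a unit at $\mathfrak l$. Then, for a fixed $d$,
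$$f_m(t(y))\ll\ell^{1/2}|r|^{1/2-\theta-\varepsilon}\|f\|_{2,d}.$$

*Proof.* We may assume that $f$ has mean zero. Choose $\kappa\in C_c^\infty(\mathbb A^\times)$ with $\kappa(1)=1$, equal to the indicator of the units outside $S$. Take its support at $S$ so small that its $F^\times$-translates are disjoint. Put
$$\tilde f\big(a(\gamma)\,s\,a(u)\big)=f(s)\kappa(u)\qquad(\gamma\in F^\times,\ s\in\mathrm{SL}_2(\mathbb A),\ u\in\operatorname{supp}\kappa),$$
and put $\tilde f=0$ elsewhere.

Then $\tilde f\in L^2(\mathrm{GL}_2(F)\backslash\mathrm{GL}_2(\mathbb A))$ has level $K_0(\mathfrak l)$ outside $S$ and bounded level at $S$. Its Sobolev norms are bounded by constant multiples of those of $f$. It is orthogonal to all functions of the determinant, so (A) applies to it.

Let $\mathcal W(f')=\int f'(n(u))\psi(-u)\,du$. Since $a(m)t(y)=y^{-1}a(r)$, we have $f_m(t(y))=\mathcal W(a(r)f')$ for a central translate $f'$ of $\tilde f$. Let $\mathfrak n$ be the ideal generated by $r$ outside $S$, and let $T(\mathfrak n)$ be the unitarily normalized Hecke operator. The Hecke relation gives
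$$f_m(t(y))=(N\mathfrak n)^{-1/2}\,\mathcal W(a(r_S)f''),\qquad f''=T(\mathfrak n)f'.$$
By (A), $\|f''\|_{2,d}\ll(N\mathfrak n)^{\theta+\varepsilon}\|f\|_{2,d}$.

We now thicken the horocycle. Let $\mathsf L$ be the lower triangular subgroup of $\mathrm{GL}_2$. Conjugation by $a(r_S)^{-1}$ is uniformly bounded on its Lie algebra. So $a(r_S)f''$ is invariant under fixed open subgroups of $\mathsf L(F_v)$ at the finite $v\in S$.

Apply (F) to $\mathsf L(F_\infty)$. Since $N\mathsf L$ is open in $\mathrm{GL}_2$, unfolding gives
$$\mathcal W(a(r_S)f'')=\langle a(r_S)f'',Y_0\rangle+\langle a(r_S)\Delta'f'',Y_1\rangle.$$
Here $\Delta'=\mathrm{Ad}(a(r_S)^{-1})\Delta$ is bounded, and $Y_i=\sum_{\gamma\in N(F)\backslash\mathrm{GL}_2(F)}p_i(\gamma\,\cdot)$ is a Poincaré series.

At $S$, the function $p_i$ is fixed, $\psi$-equivariant and compactly supported modulo $N$. Outside $S$ it is supported on $NK_0(\mathfrak l)$, where it is given by $n(u)k\mapsto\psi(u)/\mathrm{vol}\,K_0(\mathfrak l)$.

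The supports lie in a fixed compact subset of $N(F)\backslash\mathrm{GL}_2(\mathbb A)$, so each series has boundedly many nonzero terms at any point. Hence $\mathcal S(Y_i)\ll\ell^{1/2}$. Now (A) supplies the factor $|r_S|^{1/2-\theta-\varepsilon}$. ∎

*Proof of Proposition 7.* We may assume that $\int_{[O]}\Psi=0$. By (F) and approximation, it suffices to prove
$$\int_{[H_\xi]}(u*\Psi)(hg)\,dh\ll\ell^{1+\varepsilon}\varrho^{1/2-\theta-\varepsilon}\|u\|_{\infty,d'}\|\Psi\|_\infty\tag{2}$$
for a fixed $d'$ and all smooth $u$ supported in a fixed compact subset of $O(F_\infty)$. Normalize both norms to be $1$.

Let $V_m=\{z\ne0:Q(z)=m\}$, with the local measures $\tau_{m,v}=dz/dQ$. Put $r=Q(x)$.

**Step 1: a Schwartz function.** Away from the origin, $Q$ is a submersion, and the orbit maps of $O$ are submersions onto its level sets. This includes the level set $Q=0$. The following choices are therefore uniform in the admissible vector $x$.

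- At infinity, choose $\varphi_\infty$ so that $\varphi_\infty\tau_{r,\infty}$ is the image of $u(o)\,do$ under $o\mapsto o^{-1}x_\infty$. We can do this with support in a fixed compact set and with derivatives up to order $d'$ bounded.
- At a finite $v\in S$, let $\varphi_v$ be the indicator of $x_v+\varpi^A\Lambda_v$. Take $A$ fixed and so large that this coset meets $V_r$ inside one orbit of the group fixing $\Psi$. Only finitely many such functions occur.
- At $\mathfrak p^n\Vert\mathfrak l$, put $\varphi_{\mathfrak p}=q^n1_{R_nx_{\mathfrak p}}$, where $R_n=\begin{pmatrix}\mathcal O&\mathcal O\\\mathfrak p^n&\mathcal O\end{pmatrix}$. Its support meets $V_r$ in $\Gamma_0(\mathfrak p^n)x_{\mathfrak p}$.
- At all other places put $\varphi_v=1_{\Lambda_v}$.

In the Weil representation, $n(u)$ multiplies by $\psi(uQ)$, and $(t(y)\varphi)(z)=\pm|y|^2\varphi(yz)$. Consider the theta lift
$$f(s)=\int_{[O]}\Psi(o)\sum_{z\in V(F)}(s\varphi)(o^{-1}z)\,do.$$
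It has the invariance required in Lemma 8. The term $z=0$ vanishes because $\Psi$ has mean zero. Absolute convergence follows from the next step.

**Step 2: $\|f\|_{2,d}\ll\ell^{1/2+\varepsilon}$.** For $m\ne0$, both $O$ and the stabilizer of a vector in $V_m(F)$ have Tamagawa number $2$. By Witt's theorem and unfolding, any factorizable $\varphi'\geq0$ satisfies
$$\int_{[O]}\sum_{z\in V_m(F)}\varphi'(o^{-1}z)\,do=\prod_v\tau_{m,v}(\varphi'_v).$$

The same holds for $m=0$, up to a fixed constant, if we normalize $\tau_{0,v}(\Lambda_v)=1$ outside $S$. Indeed, the stabilizer of an isotropic vector is $K^1\ltimes\mathbb G_a^2$. It has finite covolume because $K$ is a field. The primitive vectors have mass $1-q^{-2}$ in this normalization, so the product converges.

A Siegel domain consists of elements $n(u)t(y_0)s$. Here $u$ lies in a fundamental domain for $F\backslash\mathbb A$, the real number $y_0\gg1$ is embedded in $F_\infty$, and $s$ lies in a fixed compact set and is integral outside $S$. By homogeneity,
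$$f_m(t(y_0)s)\ll\prod_v\tau_{my_0^2,v}(|s_v\varphi_v|).$$

At $S$ the factors are bounded: the measures have bounded density away from the origin, and they scale with degree $2$. At the finite places of $S$ they restrict $m$ to a fixed compact set. At infinity they are $O((1+\|m\|)^{-A})$ for any prescribed $A$, if $d'$ is large.

At $v\notin S$ with $v\nmid\mathfrak l$, the factor vanishes unless $m\in\mathcal O$. It is $1+O(q^{-2})$ for units and $O(1)$ in general. The product of these factors is $\ll(\ell(1+\|m\|))^\varepsilon$.

Now let $\mathfrak p^n\Vert\mathfrak l$. Let $c$ be the lower left entry of $s_{\mathfrak p}$, and put $i=\min(n,\mathrm{ord}\,c)$. The standard Gauss sum evaluation at an odd place shows that $|s_{\mathfrak p}1_{R_n}|$ is a multiple of the indicator of
$$R_n+cR_n^\vee=R_{n,i}=\begin{pmatrix}\mathcal O&\mathfrak p^{i-n}\\\mathfrak p^i&\mathcal O\end{pmatrix}.$$
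This lattice has volume $q^{n-2i}$. Unitarity then gives $|s_{\mathfrak p}\varphi_{\mathfrak p}|=q^i1_{R_{n,i}x_{\mathfrak p}}$.

On this lattice $Q$ is a unit times $z_1z_2-\varpi^{2i-n}z_3z_4$. The product of two uniform elements of $\mathcal O$ has density $(1-q^{-1})(1+\mathrm{ord}\,z)$. By convolution, $z_1z_2-\varpi^ez_3z_4$ has density $O(e+1)$ on $\mathcal O$ for $e\ge0$. Since $n\le4$, it follows that
$$\tau_{m,\mathfrak p}(|s_{\mathfrak p}\varphi_{\mathfrak p}|)\ll q^{\min(i,n-i)}\,1\big[\mathrm{ord}\,m\ge\min(0,2i-n)\big].$$

When we sum the squares over $m$, this prime contributes
$$q^{2\min(i,n-i)}\,q^{\max(0,n-2i)}\le q^n.$$
The second factor is the index by which the lattice of permitted $m$ grows. Hence $\sum_m|f_m(t(y_0)s)|^2\ll\ell^{1+\varepsilon}$.

Parseval's identity and the finite volume of the Siegel domain give $\|f\|_2\ll\ell^{1/2+\varepsilon}$. Derivatives of $f$ only change $\varphi_\infty$, so they satisfy the same bound.

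**Step 3: extracting the period.** Put $m=Q(\xi)$, so that $r=my^2$. Define $P$ on $V_m(\mathbb A)$ by
$$P(o^{-1}\xi)=\int_{[H_\xi]}\Psi(ho)\,dh.$$
For an idele $\delta$, unfolding gives
$$|\delta|^2f_m(t(y/\delta))=\pm\int_{V_r(\mathbb A)}\varphi(z/\delta)P(z/y)\,d\tau_r(z).\tag{3}$$

Obtain $\varphi'$ from $\varphi$ by using $1_{\Lambda_v}-1_{\varpi\Lambda_v}$ at each $v\notin S$ with $\varpi^2\mid r_v$. Outside $S$, the group $\mathrm{SO}(\Lambda_v)$ is transitive on the primitive vectors of a given norm. By Step 1, $P(z/y)$ is thus independent of the finite components of $z$ on the support of $\varphi'$. Hence
$$\int_{V_r(\mathbb A)}\varphi'(z)P(z/y)\,d\tau_r(z)=\prod_{v<\infty}\tau_{r,v}(\varphi'_v)\cdot\int_{[H_\xi]}(u*\Psi)(hg)\,dh.$$
Every factor in the product is $\asymp1$. Outside $S$ and $\mathfrak l$, it is $1+O(q^{-2})$ when $r_v$ is a unit. The product is therefore $\gg\varrho^\varepsilon$.

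Expand $\varphi'$ by inclusion–exclusion, and apply (3), Lemma 8 and Step 2. The left side is
$$\ll\sum_{\mathfrak d}(N\mathfrak d)^{-2}\,\ell^{1+\varepsilon}\big(\varrho\,(N\mathfrak d)^2\big)^{1/2-\theta-\varepsilon}\ll\ell^{1+\varepsilon}\varrho^{1/2-\theta-\varepsilon},$$
where $\mathfrak d$ runs over squarefree ideals prime to $S$ with $\mathfrak d^2\mid r$. This proves (2). ∎

## 6. Amplification

Take the data of Proposition 6. Put $H=H_\xi$ and $\Phi^\flat(h)=\Phi(hg)$ for $h\in D^\times(\mathbb A)$.

Let $X$ be a fixed positive power of $C$. Let $\mathcal P$ be the set of primes outside $S'$ that split in $K$ and have norm in $[X,2X]$. Then $|\mathcal P|\asymp X/\log X$.

At these primes the first projection identifies $D_{\mathfrak p}$ with $M_2(F_{\mathfrak p})$, and $\Phi^\flat$ is spherical. Let $a_{\mathfrak l}\in D^\times(\mathbb A)$ have component $\mathrm{diag}(1,\varpi^n)$ at each $\mathfrak p^n\Vert\mathfrak l$. Let $T_{\mathfrak l}$ be $\ell^{-1/2}$ times the operator of its double coset.

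**Proposition 9.** Let $e\in\{1,2\}$ and $\mathcal A=\sum_{\mathfrak p\in\mathcal P}c_{\mathfrak p}T_{\mathfrak p^e}$, with $|c_{\mathfrak p}|\le1$. Then
$$|\mathcal P|^{-2}\,\|\mathcal A\Phi^\flat\|^2_{L^2([H])}\lessapprox X^{-1}+X^{3e}C^{-1/2+\theta}.$$

*Proof.* The function $\Psi_{\mathfrak l}(b)=\Phi(ba_{\mathfrak l})\overline{\Phi(b)}$ descends to $[G]$. Its pullback to $[O]$ has level $\mathfrak l$. Also $\|\Psi_{\mathfrak l}\|_{\infty,d}\ll1$, because $\Phi$ is a fixed smooth cusp form. The double coset has degree $\asymp\ell$, so
$$|\langle T_{\mathfrak l}\Phi^\flat,\Phi^\flat\rangle|\asymp\ell^{1/2}\Big|\int_{[H]}\Psi_{\mathfrak l}(hg)\,dh\Big|.$$

Average over $\mathrm{SL}_2(\mathcal O)\times\mathrm{SL}_2(\mathcal O)$ at the primes dividing $\mathfrak l$. This gives
$$\int_{[O]}\Psi_{\mathfrak l}=\langle a_{\mathfrak l}\Phi,\Phi\rangle\int_{[O]}|\Phi|^2.$$
Put $\sigma(\mathfrak l)=\ell^{1/2}|\langle a_{\mathfrak l}\Phi,\Phi\rangle|$, a multiplicative function. Proposition 7 yields
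$$\langle T_{\mathfrak l}\Phi^\flat,\Phi^\flat\rangle\lessapprox\sigma(\mathfrak l)+\ell^{3/2}C^{-1/2+\theta}.\tag{4}$$

Write $\mathfrak p=\mathfrak P\bar{\mathfrak P}$ in $K$. The formula for spherical functions gives
$$\sigma(\mathfrak p)\le q^{-1/2}|\lambda_\Pi(\mathfrak P)\lambda_\Pi(\bar{\mathfrak P})|,\qquad\sigma(\mathfrak p^n)\ll q^{n(2\theta-1/2)}\quad(n\le4).$$
Hence $\sum_{\mathfrak p\in\mathcal P}\sigma(\mathfrak p^e)\lessapprox X^{1/2}$. For $e=1$ this uses the Rankin–Selberg bound for $\Pi$. For $e=2$ it uses $4\theta<1/2$.

Now expand $\|\mathcal A\Phi^\flat\|^2$. Each $T_{\mathfrak l}$ is self-adjoint up to a scalar of modulus one. The off-diagonal terms are bounded by (4) with $\mathfrak l=\mathfrak p^e\mathfrak p'^e$. For the diagonal terms, $T_{\mathfrak p^e}^2$ is a combination of the $T_{\mathfrak p^{2i}}$, $0\le i\le e$, with bounded coefficients. The total is $\lessapprox X+X^{2+3e}C^{-1/2+\theta}$. ∎

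### Proof of Theorem 2

Let $\phi\in\pi^D$ be the unit vector with the components of Proposition 6 at $S'$, and spherical elsewhere. The finite local L-factors in (C) are $\asymp 1$ by (A). So (C) and Proposition 6 give
$$L(\tfrac12,\mathrm{As}\,\Pi\times\pi)\lessapprox C\,|\langle\Phi^\flat,\bar\phi\rangle|^2.$$

We use the Duke–Friedlander–Iwaniec amplifier. We have $T_{\mathfrak p}^2=T_{\mathfrak p^2}+(1+q^{-1})\omega(\varpi)$. So for some $e\in\{1,2\}$, the eigenvalue of $T_{\mathfrak p^e}$ on $\bar\phi$ has modulus at least $1/2$ for at least half of $\mathcal P$.

Choose the $c_{\mathfrak p}$ so that $\mathcal A$ has eigenvalue $\gg|\mathcal P|$ on $\bar\phi$. Cauchy–Schwarz and Proposition 9 give
$$|\langle\Phi^\flat,\bar\phi\rangle|^2\lessapprox X^{-1}+X^6C^{-1/2+\theta}.$$
Take $X=C^{(1-2\theta)/14}$. ∎

### Proof of Theorem 1

Here $B=M_2(K)$. After a rational conjugation, $D=M_2(F)$ and $\Phi^\flat(h)=\Phi(hg')$. The element $g'_v$ conjugates $M_2(F_v)$ to the algebra fixing the line of $x_v$.

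This property determines $g'_v$ up to the centre and left multiplication by $\mathrm{GL}_2(F_v)$. We may translate in $h$, and we may use the explicit conjugations $a(z)$ of Section 3. So we may assume that $g'_v\in\mathrm{GL}_2(\mathcal O_{K_v})$ outside $S'$, and that $\|g_v'^{\pm1}\|\ll C(\pi_v)^{O(1)}$ in $S'$.

Let $\prod W_v$ be the Whittaker function of $\Phi$ for a fixed character trivial on $K+\mathbb A$. We may normalize the factors so that $W_v(1)=1$ outside $S$. Then $\|W_v\|\asymp1$.

Let $f_0$ be the unit vector of $\pi$ with components $\phi_v$ at $S'$, and spherical elsewhere. Extend it to a flat section $f_t$ of $\chi|\cdot|^{it}\boxplus\chi^{-1}\omega^{-1}|\cdot|^{-it}$. Put
$$Z(t)=L^{S'}(\tfrac12+it,\mathrm{As}\,\Pi\otimes\chi)\prod_{v\in S'}\mathcal R(g'_vW_v,f_{t,v}).$$

By (D), $|\mathcal R(g'_vW_v,f_{0,v})|^2\asymp|I_v|$. Proposition 6 therefore gives
$$|L(\tfrac12,\mathrm{As}\,\Pi\otimes\chi)|^2\lessapprox C\,|Z(0)|^2.\tag{5}$$
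The unfolding of Asai and Flicker [Fl] gives
$$Z(t)=c\,L^{S'}(1+2it,\chi^2\omega)\int_{[H]}\Phi^\flat\,\mathrm{Eis}(f_t).\tag{6}$$
The constant $c=C^{o(1)}$ comes from the normalization of measures.

The function $Z$ is holomorphic and $\ll C^{O(1)}$ on the disc $|t|\le1/10$. For the L-function this is the convexity bound. For the local integrals it follows from the Iwasawa decomposition, the bound on $g'_v$, and the standard estimate
$$W_v(a(y)\kappa)\ll\min(|y|^{1-2\theta-\varepsilon},|y|^{-2})$$
for $y\in F_v^\times$ and $\kappa$ in the maximal compact subgroup.

Fix a small $\varepsilon_0>0$ and put $\eta=C^{-\varepsilon_0}$. Let $\mathcal I\subset[-2\eta,2\eta]$ be any interval of length $\eta/3$. Approximate $Z$ by a Taylor polynomial of large fixed degree, and use the equivalence of norms on such polynomials. This gives
$$|Z(0)|^2\ll_{\varepsilon_0}\eta^{-1}\int_{\mathcal I}|Z(t)|^2dt+C^{-10}.\tag{7}$$

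Take $e=1$. With suitable $c_{\mathfrak p}$ of modulus one, the eigenvalue of $\mathcal A$ on $\overline{\mathrm{Eis}(f_t)}$ is
$$\lambda(t)=\sum_{\mathfrak p\in\mathcal P}\big(q^{-it}+\zeta_{\mathfrak p}q^{it}\big),\qquad|\zeta_{\mathfrak p}|=1.$$
We have
$$\lambda(0)+\frac{i\lambda'(0)}{\log X}=(2+o(1))|\mathcal P|,\qquad\lambda''(t)\ll|\mathcal P|\log^2X.$$
For one choice of the sign of $t$,
$$|\lambda(0)+t\lambda'(0)|^2\ge|\lambda(0)|^2+t^2|\lambda'(0)|^2.$$
So $|\lambda(t)|\gg\eta|\mathcal P|$ on one of the intervals $\pm[\eta,2\eta]$.

Let $\mathcal I$ be a third of that interval at distance $\gg\eta$ from the possible pole of $L(1+2it,\chi^2\omega)$. On $\mathcal I$ this L-function is $\lessapprox\eta^{-1}$.

The function $\mathcal A\Phi^\flat$ decays rapidly on $[H]$. Bessel's inequality for the continuous spectrum gives
$$\int_{\mathcal I}|\lambda(t)|^2\Big|\int_{[H]}\Phi^\flat\,\mathrm{Eis}(f_t)\Big|^2dt\ll\|\mathcal A\Phi^\flat\|^2.$$
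Combining this with (5)–(7) and Proposition 9, we obtain
$$|L(\tfrac12,\mathrm{As}\,\Pi\otimes\chi)|^2\lessapprox\eta^{-5}\,C\,\big(X^{-1}+X^3C^{-1/2+\theta}\big).$$
Take $X=C^{(1-2\theta)/8}$. Since $C\asymp C(\chi)^2$ and $\varepsilon_0$ is arbitrary, Theorem 1 follows. ∎

## References

[BB] V. Blomer, F. Brumley, On the Ramanujan conjecture over number fields, Ann. of Math. 174 (2011).

[BH] C. Bushnell, G. Henniart, *The Local Langlands Conjecture for GL(2)*, Springer, 2006.

[BJN] V. Blomer, S. Jana, P. Nelson, The Weyl bound for triple product L-functions, Duke Math. J. 172 (2023).

[BR] J. Bernstein, A. Reznikov, Subconvexity bounds for triple L-functions and representation theory, Ann. of Math. 172 (2010).

[Ch] Y. Cheng, Special value formula for the twisted triple product L-function and an application to the restricted L²-norm problem, arXiv:1810.13070.

[DL] M. Duflo, J.-P. Labesse, Sur la formule des traces de Selberg, Ann. Sci. ÉNS 4 (1971).

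[EMMV] M. Einsiedler, G. Margulis, A. Mohammadi, A. Venkatesh, Effective equidistribution and property (τ), J. Amer. Math. Soc. 33 (2020).

[Fl] Y. Flicker, Twisted tensors and Euler products, Bull. Soc. Math. France 116 (1988).

[Gr] B. Gross, Local orders, root numbers, and modular curves, Amer. J. Math. 110 (1988).

[HMN] Y. Hu, P. Michel, P. Nelson, The subconvexity bound for triple product and Rankin–Selberg L-functions, arXiv:2207.14449.

[HN] Y. Hu, P. Nelson, The subconvexity bound for standard L-function in level aspect, arXiv:2503.12310.

[HZ] F. Hirzebruch, D. Zagier, Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus, Invent. Math. 36 (1976).

[Ic] A. Ichino, Trilinear forms and the central values of triple product L-functions, Duke Math. J. 145 (2008).

[Kr] M. Krishnamurthy, The Asai transfer to GL₄ via the Langlands–Shahidi method, IMRN 2003.

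[Li] X. Li, Upper bounds on L-functions at the edge of the critical strip, IMRN 2010.

[LQ] C. Li, Z. Qi, On the second moment of L(1/2, As(f)×φ), arXiv:2607.13484.

[Mi] X. Miao, Spectral reciprocity and hybrid subconvexity bound for triple product L-functions, arXiv:2501.04022.

[MV] P. Michel, A. Venkatesh, The subconvexity problem for GL₂, Publ. Math. IHÉS 111 (2010).

[Ne] P. Nelson, Bounds for standard L-functions, arXiv:2109.15230.

[PS] D. Prasad, R. Schulze-Pillot, Generalised form of a conjecture of Jacquet and a local consequence, J. reine angew. Math. 616 (2008).

[Ra] D. Ramakrishnan, Modularity of solvable Artin representations of GO(4)-type, IMRN 2002.

[Sa] H. Saito, On Tunnell's formula for characters of GL(2), Compositio Math. 85 (1993).

[ST] K. Soundararajan, J. Thorner, Weak subconvexity without a Ramanujan hypothesis, Duke Math. J. 168 (2019).

[Tu] J. Tunnell, Local ε-factors and characters of GL(2), Amer. J. Math. 105 (1983).

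[Ve] A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, Ann. of Math. 172 (2010).

[Ya] L. Yang, Relative trace formula, subconvexity and quantitative nonvanishing of Rankin–Selberg L-functions for GL(n+1)×GL(n), arXiv:2309.07534.
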